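\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent {\bf Proof:}}{$\Box$ \vspace{2 ex}}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\DD{{\mathcal D}}
\def\UU{{\mathcal U}}
\def\GG{{\mathcal G}}
\def\HH{{\mathcal H}}
\def\BB{{\mathcal B}}
\def\YY{{\mathcal Y}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\adj{{\rm adj}}
\def\Disc{{\rm Disc}}

\title{How many hyperelliptic curves over $\Q$ have a rational point?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In this article we count the hyperelliptic curves over $\Q$ of a fixed large genus that have a rational point. Fix $g\geq2$, put $n=2g+2$, and consider the curves
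$$C_f:\ z^2=f(x,y)=f_0x^n+f_1x^{n-1}y+\cdots+f_ny^n,$$
where $f$ has integer coefficients and nonzero discriminant. We order them by the height $H(f)=\max|f_i|$, so that about $(2X)^{n+1}$ have height at most $X$. Bhargava~\cite{B} proved that the lower density $\rho_g$ of the curves without rational points satisfies $\rho_g=1-o(2^{-g})$. One expects that $\rho_g=1$, and more precisely that the number of curves with a rational point has order $X^{n+1/2}$; see~\cite{Gr,St}. This is the order of the number of forms for which $f_0$ is a square.

For $P=(a:b)\in\P^1(\Q)$, with $a,b$ coprime integers, put $H(P)=\max\{|a|,|b|\}$. The height of a rational point of $C_f$ will mean that of its image in $\P^1$. Let $N_\kappa(X)$ be the number of $f$ with $H(f)\leq X$ such that $C_f$ has a rational point of height at most $X^\kappa$, and set
$$\gamma_g=\frac14\sum_{(a:b)\in\P^1(\Q)}\ \int_{[-1,1]^{n+1}}\frac{df_0\cdots df_n}{|f(a,b)|^{1/2}}.$$
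We prove:

\begin{theorem}\label{main}
Let $g\geq10^4$ and $0<\kappa\leq2^{g/10}$. Then $N_\kappa(X)\sim\gamma_gX^{n+1/2}$ as $X\to\infty$.
\end{theorem}

For density zero alone, the exponent can be taken larger still.

\begin{theorem}\label{zero}
Let $g\geq2$ and $\kappa=4^g/(100(g+1))$. Then $N_\kappa(X)=O(X^{n+1-1/(51n)})$.
\end{theorem}

Both theorems are unconditional. Because $\kappa$ may grow exponentially with $g$, any height bound $H(P)\ll_gH(f)^{\kappa(g)}$ with $\log\kappa(g)=o(g)$ turns them into statements about {\it all} rational points, in every sufficiently large genus. A bound with $\kappa(g)$ polynomial in $g$ has recently been announced by Alp\"oge and an anonymous collaborator. We quote it from~\cite[\S2.1]{As}.

\medskip\noindent
{\bf (EM)} {\it Suppose that an absolutely irreducible polynomial in two variables over $\Q$ has total degree at most $D$, has coefficients of logarithmic height at most $\eta$, and defines a curve of geometric genus at least $2$. Then the coordinates of each of its rational zeros have logarithmic height at most}
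$$(15D)^{2\cdot10^9}(1+\eta)+(15D)^{4\cdot10^{16}}.$$
According to~\cite{As}, Sutherland has reported that a Lean proof of this bound passed verification. We have not examined that proof, so we keep (EM) as an explicit hypothesis.

\begin{theorem}\label{all}
Assume {\rm (EM)}. Then $\rho_g=1$ for every $g\geq5\cdot10^{10}$. For every $g\geq10^{12}$,
$$\#\{f:\ H(f)\leq X,\ C_f(\Q)\neq\varnothing\}\ \sim\ \gamma_gX^{n+1/2}.$$
\end{theorem}

The locally soluble curves have positive density by Poonen and Stoll~\cite{PS}, whence:

\begin{corollary}
Assume {\rm (EM)}, and fix $g\geq5\cdot10^{10}$. Then $100\%$ of the locally soluble hyperelliptic curves over $\Q$ of genus $g$ fail the Hasse principle.
\end{corollary}

We do not prove that $\rho_g=1$ in small genus, even under (EM). Our range of $\kappa$ is limited by the degree of a two-cover, and we have no parametrization of higher covers.

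We start, as in~\cite{B}, from the fact that a rational point on $C_f$ gives an integral pencil of quadrics with determinant $\pm f$. A typical reduced pencil has entries of size $T=X^{1/n}$. Counting all such pencils, with or without local conditions, saves only a constant factor. We use the further fact that the point lifts to a two-cover attached to the pencil, and we show that this is possible for very few pencils.

To do so, we apply the determinant method on linear spaces of pencils. On a suitable space of diagonal pencils, the cover amounts to taking square roots of the coordinates, and each square root saves a factor $T^{1/2}$. The saving depends only on a rank condition on Taylor coefficients. That condition is Zariski open, so it also holds on a general linear space through a general pencil. Taken together, the $n$ square roots would save $T^{n/2}=X^{1/2}$. This is not quite enough for Theorem~\ref{main}, since some of them must pay for the height of the point. We gain the missing amount by letting roots of $f$ collide in threes. A del Pezzo surface of degree $2$ then appears, on which one square root saves $T^{7/12}$.

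The results of~\cite{B} were extended to points of odd degree by Bhargava, Gross, and Wang~\cite{BGW}, and to global fields by Bhargava, Shankar, and Wang~\cite{BSW}. For fixed genus, the closest earlier work is that of Laga and Thorne~\cite{LT}. Using the reduction theory of pencils, they show that on $100\%$ of the curves $C_f$ the points of odd degree at most $2g-1$ have height at least a power of $H(f)$, with an exponent that stays bounded as $g$ grows. Stoll~\cite{St} computed the contribution of points of small height in genus $2$ and conjectured that it is the main term; Lemma~\ref{small} below is that computation in general genus.

The determinant method is due to Bombieri and Pila~\cite{BP}, and its $p$-adic form to Heath-Brown~\cite{HB}. The idea of applying it to unramified covers appears in~\cite{EV,HBT,ELV}. Generating jets by degeneration and leading monomials is a familiar way to bound Seshadri constants; see~\cite{Ito}.

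The paper is arranged as follows. Section~\ref{cover} constructs the pencil and the point on its cover. Section~\ref{jets} proves the rank condition, and Section~\ref{det} deduces that few pencils in a box carry a point. Section~\ref{red} treats reduction theory and the cusp. The theorems are proved in Section~\ref{proofs}. Implied constants may depend on $g$ and on any parameters that have been fixed.

\section{Construction of a point on a two-cover from a rational point}\label{cover}

Let $V$ be the affine space of pairs $(A,B)$ of symmetric $n\times n$ matrices. We write a pair as a pencil $v=Ax-By$ and put $f_v=(-1)^{n/2}\det v$. Over $\Z[1/2]$, let $\UU\subset V\times\P^1$ be the open set of pairs $(v,P)$, with $P=(a:b)$, such that $\Disc(f_v)f_v(a,b)\neq0$. Define
$$\DD=\{(v,P,u)\in\UU\times\P^{n-1}:\ u^t\,\adj(v)\,u\ \mbox{ is a multiple of }(bx-ay)^{n-1}\},$$
where $\adj$ denotes the adjugate. An element $G\in\GL_n$ acts on $\DD$ by $(v,P,u)\mapsto(GvG^t,P,Gu)$. The group $\SL_2$ acts on $v$ and $P$ by linear substitution, and fixes $u$.

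\begin{lemma}\label{etale}
{\rm (a)} The map $\DD\to\UU$ is finite \'etale of degree $2^{n-1}$.

{\rm (b)} Two points of $\DD(\C)$ with the same $f_v$ and the same $P$ are $\GL_n(\C)$-equivalent.

{\rm (c)} Let $(v,P,u)\in\DD(\Q)$ with $v$ integral. If $H(P)$ and the coefficients of $v$ are bounded by $Z\geq2$, then $H(u)\leq Z^{O(1)}$.
\end{lemma}

\begin{proof}
Over an algebraically closed field of characteristic not $2$, a pencil with separable determinant is equivalent to ${\rm diag}(\ell_1,\ldots,\ell_n)$, where the $\ell_j$ are pairwise nonproportional linear forms. Then
$$u^t\,\adj(v)\,u=\sum_ju_j^2\prod_{i\neq j}\ell_i.$$
These $n$ products are a basis of the forms of degree $n-1$. As $f_v(a,b)\neq0$, no coordinate of $(bx-ay)^{n-1}$ in this basis vanishes. So each geometric fiber consists of $2^{n-1}$ points, cut out transversally by $n-1$ equations and permuted transitively by sign changes. This gives (a) and (b). It also shows that $u$ is obtained from $v$ and $P$ by a bounded number of field operations and extractions of roots of polynomials of degree at most $n$. The standard estimates for Weil heights now give (c).
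\end{proof}

If $\ell_j=a_j(x-\theta_jy)$ and $P=(\xi:1)$, then evaluation at $(\theta_j,1)$ shows that, up to a common factor,
\begin{equation}\label{diag}
u_j^2=\frac{a_j(\theta_j-\xi)^{n-1}}{\prod_{i\neq j}(\theta_j-\theta_i)}.
\end{equation}

The pencil in the next proposition is a variant of the one in~\cite[\S2]{B}.

\begin{proposition}\label{lift}
Let $f$ be an integral form of degree $n$ with nonzero discriminant and no rational linear factor. Suppose that $f(a,b)=c^2$ with $a,b$ coprime. Then there is a point $(v,(a:b),u)\in\DD(\Q)$ with $v\in V(\Z)$ and $f_v=f$.
\end{proposition}

\begin{proof}
Put $\ell=bx-ay$, and choose an integral linear form $\mu$ with $\mu(a,b)=1$. Then $f=c^2\mu^n+\ell h$, where $h=\sum_{i=0}^{2g+1}h_i\ell^{2g+1-i}\mu^i$ and $h_i\in\Z$. Let $E$ be the $g\times(g+1)$ matrix with $-\mu$ on the diagonal, $\ell$ on the superdiagonal, and zeros elsewhere. Its vector of signed maximal minors is $\pm\zeta$, where $\zeta=(\ell^g,\ell^{g-1}\mu,\ldots,\mu^g)^t$. Hence, for any symmetric $Y$ of size $g+1$,
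$$\det\begin{pmatrix}0&E\\E^t&Y\end{pmatrix}=(-1)^g\,\zeta^tY\zeta.$$
Take $Y={\rm diag}(h_{2i}\ell+h_{2i+1}\mu)_{0\leq i\leq g}$, so that $\zeta^tY\zeta=h$. With $e=(0,\ldots,0,1)^t\in\Z^{g+1}$, put
$$v=\begin{pmatrix}-\ell&0&c\mu\,e^t\\0&0&E\\c\mu\,e&E^t&Y\end{pmatrix}.$$
Eliminating the first row and column replaces $Y$ by $Y+c^2\mu^2ee^t/\ell$. Thus $\det v=(-1)^{g+1}(\ell h+c^2\mu^n)$, that is, $f_v=f$.

The first standard basis vector $u_0$ satisfies $u_0^t\,\adj(v)\,u_0=(-1)^gh$. Write $v=A'\ell-B'\mu$. Then $A'$ is invertible, since $\mu\nmid f$, and we set $u=(B'A'^{-1})^{n/2}u_0$. When $v$ is diagonalized, $B'A'^{-1}$ becomes diagonal, with entries the values of $\ell/\mu$ at the roots of $f$. So at each root of $f$,
$$u^t\,\adj(v)\,u=(-1)^g(\ell/\mu)^nh=(-1)^{g+1}c^2\ell^{n-1}.$$
The outer terms have degree $n-1$, and are therefore equal identically. Finally $u\neq0$, because $c\neq0$.
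\end{proof}

\section{Jets along linear spaces of pencils}\label{jets}

In this section and the next, fix a rational number $w_0>0$ and integers $q,q'\geq0$, not both zero, with $\nu:=n-3q-q'\geq1$. Put
$$k=4q+q',\qquad d=2^{\nu-1},\qquad\delta=\frac1{dw_0}.$$
We use variables $t_0,\ldots,t_k$ of weights $w_0,\ldots,w_k$. Here $w_1,\ldots,w_k$ consists of $q$ copies of $(\frac23,\frac34,\frac12,\frac12)$ and $q'$ copies of $\frac12$, so the total weight is
$$W=w_0+\frac{29}{12}\,q+\frac12\,q'.$$
Let $\mathfrak a_m$ be the ideal of power series generated by the monomials of weight at least $m$.

A {\it frame} is a tuple $L=(v_1,\ldots,v_k)\in V^k$. Let $\Lambda$ be a field of characteristic not $2$, or $\Z_p$ with $p$ odd. Let $Q=(v,(a:b),u)\in\DD(\Lambda)$ and $L\in V(\Lambda)^k$. We work in a chart in which $b$ and $u_n$, say, are units, and put $\xi=a/b+t_0$. By Lemma~\ref{etale}(a), there is a unique vector $u(t)$ over $\Lambda[[t_0,\ldots,t_k]]$, with $u_n(t)=1$, such that
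$$\bigl(v+t_1v_1+\cdots+t_kv_k,\ (\xi:1),\ u(t)\bigr)$$
is a point of $\DD$ specializing to $Q$. For integers $m\geq0$, let $\HH_m$ be the $\Lambda$-span of the series
\begin{equation}\label{span}
t_1^{\alpha_1}\cdots t_k^{\alpha_k}\;\xi^j\;u_1(t)^{e_1}\cdots u_n(t)^{e_n},\qquad
\sum\alpha_i\leq m,\quad0\leq j\leq\delta m,\quad\sum e_i=n.
\end{equation}

\begin{proposition}\label{jetprop}
There is a positive integer $C_0$ such that, for every $M$, some pair $(Q,L)$ over $\Lambda=\C$ satisfies
\begin{equation}\label{good}
\HH_m+\mathfrak a_{m-C_0}=\Lambda[[t_0,\ldots,t_k]]\qquad\mbox{for all }m\leq M.
\end{equation}
\end{proposition}

\begin{proof}
We take $v+\sum t_iv_i$ to be diagonal, with its entries divided into groups. Each group has its own complex number $\lambda$, these numbers being distinct, and its own variables from among $t_1,\ldots,t_k$. For a small $\eta\neq0$, the groups are:
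\begin{itemize}
\item $\nu$ constant entries $x-\lambda y$, among them the $n$-th entry $x-\lambda_ny$;
\item $q'$ single entries $(1+z)(x-\lambda y)$, where $z$ has weight $\frac12$;
\item $q$ triples of entries
$$(1+z_1)(x-\lambda y)-\eta z_2y,\qquad(1+z_\pm)\bigl(x-(\lambda\pm\eta)y\bigr),$$
where $z_1,z_2,z_+,z_-$ have weights $\frac23,\frac34,\frac12,\frac12$.
\end{itemize}
Let $P=(\xi_0:1)$, with $\xi_0$ general. Dividing each $u_j(t)$ by its constant term does not change $\HH_m$. We do so, and let $\eta\to0$.

The roots in a triple are $\lambda+\eta\vartheta$ and $\lambda\pm\eta$, where $\vartheta=z_2/(1+z_1)$. Differences of roots from different groups tend to nonzero constants. Hence, by (\ref{diag}), the normalized series $u_j(t)$ for the three kinds of groups converge coefficientwise to
\begin{equation}\label{limit}
\chi_\lambda;\qquad\chi_\lambda(1+z)^{1/2};\qquad
\chi_\lambda\Bigl(\frac{1+z_1}{1-\vartheta^2}\Bigr)^{1/2},\quad
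\chi_\lambda\Bigl(\frac{1+z_\pm}{1\mp\vartheta}\Bigr)^{1/2}.
\end{equation}
Here $\chi_\lambda\in1+t_0\C[[t_0]]$ is a constant multiple of $((\lambda-\xi)/(\lambda_n-\xi))^{(n-1)/2}$. Condition (\ref{good}) says that finitely many matrices of Taylor coefficients define surjections. It therefore suffices to prove it for the series (\ref{limit}).

Order the monomials first by the exponent of $t_0$, then by total degree in all the variables $z_1$ and $z_2$, then by total degree in all the variables $z_2$, and finally lexicographically. The {\it leading monomial} of a series is the least one occurring in it; leading monomials are multiplicative. We show that every monomial of weight less than $m-C_0$ is the leading monomial of an element of $\HH_m$. This gives a triangular matrix of coefficients, and hence (\ref{good}). The element will be a product of factors of three kinds.

\smallskip
{\it The variable $t_0$.} The constant entries other than the $n$-th give $\nu-1$ series $\chi_\lambda$. Since $n-1$ is odd, their $d$ squarefree products are linearly independent over $\C(\xi)$. Multiplying these by $\xi^j$ for $0\leq j\leq\delta m$, we obtain more than $d\delta m=m/w_0$ linearly independent functions of $\xi$. As $\xi_0$ is general, their Wronskian is nonzero at $\xi_0$ for each $m\leq M$. So every $t_0^i$ with $w_0i\leq m$ is the leading monomial of a linear combination of them.

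\smallskip
{\it The variables of weight $\frac12$.} Let $z$ be one of these, including $z_\pm$. We have
$$((1+z)^{1/2}-1)^i=F_0(z)+F_1(z)(1+z)^{1/2},\qquad\deg F_0,\ \deg F_1\leq i/2.$$
Replace $(1+z)^{1/2}$ on the right by the corresponding series in (\ref{limit}). This adds only monomials divisible by $t_0$ or by a variable $z_2$, so the leading monomial remains $z^i$.

\smallskip
{\it The variables $z_1,z_2$.} Put $\omega=((1+z_1)^3-(1+z_1)z_2^2)^{1/2}$, and let $\omega_i$ be its homogeneous part of degree $i$. From
$$\omega=(1+z_1)^{3/2}-\tfrac12z_2^2(1+z_1)^{-1/2}-\tfrac18z_2^4(1+z_1)^{-5/2}-\cdots$$
we find
$$\omega_3=-\tfrac1{16}z_1(z_1^2-4z_2^2),\qquad\omega_4=\tfrac1{128}(3z_1^4-24z_1^2z_2^2-16z_2^4).$$
The series $F_0+F_1\omega$, with $F_0,F_1\in\C[z_1,z_2]$, form a ring. Give such a series the degree $\max\{\deg F_0,\deg F_1+2\}$, which is subadditive on products. Then $\phi=\omega-\omega_0-\omega_1-\omega_2$ has degree $2$ and lowest form $\omega_3$. The series $z_1\phi$ and $\psi=\phi-\omega_3$ have degree $3$, and lowest forms $z_1\omega_3$ and $\omega_4$.

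These two quartics are coprime, so $\C[z_1,z_2]$ is a finite graded module over $\C[z_1\omega_3,\omega_4]$. Express $z_2^j$ homogeneously in terms of a fixed set of homogeneous generators, and substitute $z_1\phi$ and $\psi$ for the two quartics. We obtain an element of degree at most $\frac34j+O(1)$ with lowest form $z_2^j$. The leading monomial of $\phi$ is $z_1^3$. Multiplying by $\phi^{\lfloor i/3\rfloor}z_1^{i-3\lfloor i/3\rfloor}$ therefore gives an element of degree at most $\frac23i+\frac34j+O(1)$ with leading monomial $z_1^iz_2^j$. Now multiply it by the unit $1+z_1$, and use
$$(1+z_1)\,\omega=\bigl((1+z_1)^2-z_2^2\bigr)\Bigl(\frac{1+z_1}{1-\vartheta^2}\Bigr)^{1/2}.$$
Replacing this square root by the corresponding series in (\ref{limit}) adds only multiples of $t_0$, and preserves the leading monomial.

\smallskip
Each of $u_1(t),\ldots,u_{n-1}(t)$ occurs in only one factor, and to degree at most one. The polynomial coefficients of the product have degree at most $\delta m$ in $\xi$. Their degree in $t_1,\ldots,t_k$ exceeds the weight of the prescribed monomial by at most a constant $C_0$, independent of $m$ and $M$. So the product lies in $\HH_m$.
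\end{proof}

A linear change of homogeneous coordinates on $\P^1$ or $\P^{n-1}$ multiplies $\HH_m$ and $t_0$ by units. Thus (\ref{good}) does not depend on the chart, and is invariant under $\GL_n\times\SL_2$ acting on both $Q$ and $L$. The Taylor coefficients of $u(t)$ are regular functions of $(Q,L)$ on each chart. Hence (\ref{good}) defines an open subscheme $\GG_M\subset\DD\times V^k$. By Nakayama's lemma, (\ref{good}) holds over $\Z_p$ at every point of $\GG_M(\Z_p)$.

Let $\DD_M$ be the projection of $\GG_{M,\Q}$ to $\DD_\Q$. It is open, invariant under $\GL_n\times\SL_2$, and nonempty by Proposition~\ref{jetprop}.

\section{Counting the pencils in a box that carry a point}\label{det}

Fix $\varepsilon>0$, and put
\begin{equation}\label{params}
\beta=\frac{\varepsilon dw_0}3,\qquad S=k-(1+\varepsilon)W.
\end{equation}
Note that $\beta\delta=\varepsilon/3$. A {\it box} is a subset of $V(\Z)$ obtained by bounding the absolute value of each coordinate, and the bounds are its {\it sides}. In this section we prove:

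\begin{theorem}\label{box}
For each $K\geq1$ there is an $M$ with the following property. Let $T\geq2$, and let $\BB$ be a box with sides in $[T,T^K]$. Then the number of $v\in\BB$ for which there is a point $(v,P,u)\in\DD_M(\Q)$ with $H(P)\leq T^\beta$ is $O(T^{-S}\#\BB)$.
\end{theorem}

\subsection{Points in one residue class}

Fix a positive integer $e$ such that all $ew_i$ are integers.

\begin{lemma}\label{class}
For each $K'$ there is an $M$ with the following property. Let $T>M$, and let $p$ be an odd prime with $p^e\geq T^{1+\varepsilon}$. Let $Q=(v,P,u)\in\DD(\Q)$, and let $L$ be an integral frame with $(Q,L)\in\GG_M(\Z_p)$. Then there are at most $M$ integral vectors $(t_1,\ldots,t_k)\in[-T,T]^k$ for which some point $(v+\sum t_iv_i,P',u')\in\DD(\Q)$ satisfies $H(P')\leq T^\beta$, $H(u')\leq T^{K'}$, and
$$t_i\equiv0\pmod{p^{ew_i}},\qquad P'\equiv P\pmod{p^{ew_0}},\qquad u'\equiv u\pmod p.$$
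\end{lemma}

\begin{proof}
Suppose there are $M+1$ such vectors, and choose one point for each. Use primitive integral coordinates, and the chart in which $b$ and $u_n$, say, are $p$-adic units. At each of our points, with $P'=(a':b')$, put $t_0=a'/b'-a/b$. By Hensel's lemma, $u(t)$ takes the value $u'/u_n'$ there. For an integer $m\geq0$, all elements of $\mathfrak a_m$ take values in $p^{em}\Z_p$.

Let $r(m)$ be the rank of the matrix of values of the functions (\ref{span}) at our points. It is nondecreasing, and is bounded in terms of $m$ independently of $M$. Also $r(m)\geq m+1$ for $m\leq M$, because polynomials of degree $m$ in $t_1,\ldots,t_k$ can take arbitrary values at $m+1$ distinct vectors.

Fix $I\leq M$, and put
$$N=r(I),\qquad\Sigma=\sum_{m=0}^{I-1}\bigl(N-r(m)\bigr).$$
Choose $N$ of the functions (\ref{span}), linearly independent on our points, so that the first $r(m)$ belong to the spanning set of $\HH_m$ for each $m\leq I$. Their degrees in $t_1,\ldots,t_k$ add up to at most $\Sigma$. Choose $N$ points at which their matrix of values is nonsingular, and multiply the row of each point by the $p$-adic unit $(b')^{\lfloor\delta I\rfloor}(u_n')^n$. The determinant $\Delta$ is then a nonzero integer, and
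$$|\Delta|\leq N!\;T^{\Sigma+N(\beta\delta I+nK')}\leq T^{\Sigma+N(\varepsilon I/3+nK'+2)}.$$

Let $C_0<m<I$. By (\ref{good}), the matrix is congruent modulo $p^{e(m-C_0)}$ to a matrix over $\Z_p$ of rank at most $r(m)$. So at least $N-r(m)$ of its elementary divisors are divisible by $p^{e(m-C_0)}$. Summing over $m$ gives ${\rm ord}_p\Delta\geq e(\Sigma-(C_0+1)N)$. Comparing the two estimates, we obtain
$$(1+\varepsilon)\bigl(\Sigma-(C_0+1)N\bigr)\leq\Sigma+N(\varepsilon I/3+nK'+2).$$
Thus $\Sigma\leq(I/3+C_1)N$, where $C_1$ is independent of $I$ and $M$.

Put $R(I)=\sum_{m<I}r(m)=IN-\Sigma$ and $I_0=\lceil15C_1\rceil$. For $I_0\leq I\leq M$ we have shown that $R(I)\geq\frac35I\,r(I)$, whence
$$R(I+1)\leq\Bigl(1+\frac5{3I}\Bigr)R(I)\leq\Bigl(1+\frac1I\Bigr)^{5/3}R(I).$$
Therefore $M^2/2\leq R(M)\leq M^{5/3}R(I_0)$. Since $R(I_0)$ is bounded independently of $M$, this is false for large $M$.
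\end{proof}

\subsection{Proof of Theorem~\ref{box}}

By Lemma~\ref{etale}(c), the points in question satisfy $H(u)\leq T^{K'}$, where $K'$ depends only on $n$, $K$, and $\beta$. Choose $M$ by Lemma~\ref{class}. We may assume that $T$ is large.

Integral frames are Zariski dense in $V^k$. So the open sets $\{Q:(Q,L)\in\GG_M\}$, with $L$ integral, cover $\DD_M$, and finitely many of them suffice. We may thus fix one frame $L$. Let $\BB_L$ be the set of $v\in\BB$ having a rational point $Q_v=(v,P,u)$ with $H(P)\leq T^\beta$ and $(Q_v,L)\in\GG_M$.

The complement of $\GG_M$ in its closure in $V\times\P^1\times\P^{n-1}\times V^k$ is defined by finitely many integral polynomials. One of them takes a nonzero value, of size $T^{O(1)}$, at $(Q_v,L)$. For every odd prime $p$ not dividing this value, $(Q_v,L)\in\GG_M(\Z_p)$. Only $O(1)$ primes with $T^{1+\varepsilon}\leq p^e\leq2^eT^{1+\varepsilon}$ can divide the value. Hence there is a set of $O(1)$ primes in this range containing a suitable prime for every $v\in\BB_L$.

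Now fix $v'\in V(\Z)$, and consider the integral $t\in[0,T]^k$ for which $v=v'+\sum t_iv_i$ lies in $\BB_L$. Sort them according to the prime $p$, the residues $t_i$ modulo $p^{ew_i}$, the point $P$ modulo $p^{ew_0}$, and the point $u$ modulo $p$. By Lemma~\ref{etale}(a), there are $O(T^{(1+\varepsilon)W})$ classes. Each has at most $M$ members, by Lemma~\ref{class} centered at any one of them. So there are $O(T^{k-S})$ such $t$.

Every $v\in\BB_L$ has at least $T^k$ representations $v'+\sum t_iv_i$ of this kind, and in all of them $v'$ lies in a bounded dilate of $\BB$. Therefore $T^k\#\BB_L\ll T^{k-S}\#\BB$, as required. $\Box$

\subsection{The exceptional forms}

Fix $M$. Call an integral form $f$ {\it exceptional} if it has a rational linear factor, or if there is a point $(v,(a:b),u)\in\DD(\Q)\setminus\DD_M(\Q)$ with $f_v=f$ and $f(a,b)$ a square.

\begin{proposition}\label{exc}
The number of exceptional forms of height at most $X$ is $O(X^{n+1/3})$.
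\end{proposition}

\begin{proof}
We may discard the forms on any fixed hypersurface, as they number $O(X^n)$. If $f_0f_n\neq0$, then a rational root $(a:b)$ satisfies $a\mid f_n$ and $b\mid f_0$, and determines $f_1$ from the other coefficients. The divisor bound thus disposes of the forms with a linear factor.

Let $\YY\subset\mathbb A^{n+1}\times\P^1$ be the closure of the image of $\DD_\Q\setminus\DD_M$ under $(v,P,u)\mapsto(f_v,P)$. By Lemma~\ref{etale}(b), this image is disjoint from the image of $\DD_M$, which is constructible and dense. So $\YY$ is a proper closed subset. It is invariant under $\SL_2$ and under scaling of $f$, and so are its $\Q$-irreducible components.

We need only consider a component that dominates $\mathbb A^{n+1}$. It is defined by an irreducible polynomial $\Phi(f;a,b)$, homogeneous of some degree $j\geq1$ in $(a,b)$. Since $\SL_2$ has no nontrivial characters, $\Phi$ is invariant. The element $-1\in\SL_2$ fixes $f$, so $j$ is even.

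The function field $F$ of the component has degree $j$ over $\Q(f_0,\ldots,f_n)$. Invariance under scaling gives $F=F_0(f_0)$, where $F_0$ is the subfield of scaling invariants and $f_0$ is transcendental over $F_0$. With $\xi=a/b$, the element $f(\xi,1)$ is nonzero by the definition of $\UU$, and so lies in $f_0F_0^\times$. It is therefore not a square in $F$. Hence $F(\sqrt{f(\xi,1)})$ has degree $2j\geq4$ over $\Q(f_0,\ldots,f_n)$.

Choose a primitive element with monic minimal polynomial $\Theta\in\Z[f_0,\ldots,f_n][Z]$. Away from a hypersurface, each exceptional $f$ arising from our component gives a separable specialization of $\Theta$ with a rational root. The Galois group of that specialization lies in a point stabilizer, and so has index at least $4$ in the Galois group of $\Theta$.

We now apply a theorem of Castillo and Dietmann~\cite[Thm.~1]{CD}. For a fixed irreducible integral polynomial in $Z$ and $s$ parameters, with Galois group $\Gamma$, it states that the number of integral specializations of height at most $X$ with Galois group $\Gamma'\subset\Gamma$ is $O_\eta(X^{s-1+1/[\Gamma:\Gamma']+\eta})$ for every $\eta>0$. With $s=n+1$, this completes the proof.
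\end{proof}

\section{Reduction theory and the cusp}\label{red}

\subsection{Construction of reduced pencils}

The norm used here is a version of the reduction covariant of~\cite{CFS,LT}. Let $v=(A,B)\in V(\Z)$. Suppose that $f=f_v$ has nonzero discriminant, $f_0\neq0$, and $H(f)\leq X$. As quadratic forms on $\Z^n$, we have $A=\sum l_j^2$ and $B=\sum\theta_jl_j^2$, where the $\theta_j$ are the roots of $f(x,1)$ and the complex linear forms $l_j$ are unique up to sign. Put
$$\|w\|^2=\sum_j\max\{1,|\theta_j|\}\,|l_j(w)|^2.$$
Complex conjugation permutes the $l_j$ up to sign, so this form has a real Gram matrix. Its determinant is the Mahler measure $|f_0|\prod\max\{1,|\theta_j|\}$, which is $O(X)$. By Cauchy--Schwarz, $|A(w,w')|$ and $|B(w,w')|$ are at most $\|w\|\|w'\|$.

Minkowski's reduction theory gives a basis $e_1,\ldots,e_n$ of $\Z^n$, in order of increasing length, with $\prod\|e_i\|\ll X^{1/2}$. Round the lengths up to integral powers of $2$, and enlarge them by a common power of $2$ if necessary. We obtain $s_1\leq\cdots\leq s_n$ such that, in this basis,
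$$\|e_i\|\leq s_i,\qquad s_1\cdots s_n\asymp X^{1/2},\qquad|a_{ij}|,\,|b_{ij}|\leq s_is_j.$$
We call $s=(s_1,\ldots,s_n)$ the {\it shape} of $v$.

If $s_is_{n-i}<1$ for some $i\leq n/2$, then the upper left $i\times(n-i)$ block of $v$ vanishes. As observed in~\cite{B}, $\det v$ is then divisible by the square of an $i\times i$ minor, which is impossible. Thus
\begin{equation}\label{nondeg}
s_is_{n-i}\geq1\qquad(1\leq i<n).
\end{equation}
It follows that $s_1\cdots s_{n-1}\geq1$, so $s_n\ll X^{1/2}$ and $s_1\gg X^{-1/2}$. In particular, there are $O((\log X)^n)$ shapes.

\begin{lemma}\label{deep}
If $s_gs_{g+1}<1$, then $C_f$ has a rational point of height at most $C_2X$, where $C_2$ depends only on $n$.
\end{lemma}

\begin{proof}
In the upper left block of $v$ of size $g+1$, only the last diagonal entry can be nonzero. It is an integral linear form with coefficients at most $s_{g+1}^2\ll X$, so it has a zero $(a:b)$ of height $O(X)$. The whole block vanishes there. Hence $f(a,b)$ is the square of the determinant of the upper right block.
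\end{proof}

Let $\BB(s)$ be the box $|a_{ij}|,|b_{ij}|\leq n^2s_is_j$. The vectors $e_j+\sum_{i<j}m_{ij}e_i$, with integers $1\leq m_{ij}\leq s_j/s_i$, form a basis and have lengths at most $ns_j$. Different choices of the $m_{ij}$ give different pencils, because the stabilizer of $v$ is finite and so contains no nontrivial unipotent element. Hence
\begin{equation}\label{mult}
\#\bigl(\GL_n(\Z)\cdot v\,\cap\,\BB(s)\bigr)\geq\prod_{i<j}s_j/s_i.
\end{equation}
Write $\sigma_i=\log s_i$ and $x^\pm=\max\{0,\pm x\}$. We have $\#\BB(s)\asymp\prod_{i\leq j}\max\{1,s_is_j\}^2$ and $\prod_{i\leq j}(s_is_j)^2\asymp X^{n+1}$. Therefore
\begin{equation}\label{triv}
\#\BB(s)\prod_{i<j}s_i/s_j\ \asymp\ X^{n+1/2}\exp(-\Psi),
\end{equation}
where
$$\Psi=\sum_{i<j}(\sigma_j-\sigma_i)-2\sum_{i\leq j}(\sigma_i+\sigma_j)^--\sum_i\sigma_i.$$

\subsection{An estimate for the cusp}

\begin{lemma}\label{cusp}
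If $s_gs_{g+1}\geq1$, then
$$\Psi\geq-n\sigma_1^+\qquad\mbox{and}\qquad\Psi\geq\frac12\sum_i\sigma_i-\frac{3n}4(\sigma_1+\sigma_2)^+.$$
\end{lemma}

\begin{proof}
We use only that the $\sigma_i$ are nondecreasing, that $\sigma_i+\sigma_{n-i}\geq0$ by (\ref{nondeg}), and that $\sigma_g+\sigma_{g+1}\geq0$. For $\tau>0$, put $\sigma_i(\tau)={\rm sgn}(\sigma_i)$ if $|\sigma_i|>\tau$, and $\sigma_i(\tau)=0$ otherwise. Then $\sigma_i=\int_0^\infty\sigma_i(\tau)\,d\tau$. This truncation is odd and nondecreasing. So it preserves our hypotheses, and $\sigma_i(\tau)+\sigma_j(\tau)$ never has sign opposite to $\sigma_i+\sigma_j$. Each term in the two inequalities is thus the integral of the same term for $\sigma(\tau)$, and we may assume that $\sigma\in\{-1,0,1\}^n$.

Suppose that $-1$, $0$, $1$ occur $a$, $b$, $a+m$ times respectively. Then $\sum\sigma_i=m$, and
$$\Psi=ab+b(a+m)+2a(a+m)-2a(a+1)-2ab-m=2a(m-1)+(b-1)m.$$
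We have $m\equiv b\pmod2$ and $m\geq0$. If $a\geq1$, then $\sigma_a+\sigma_{n-a}\geq0$ forces $m\geq1$.

If $(a,b)=(0,0)$ then $\Psi=-n$, and if $(a,b)=(0,1)$ then $\Psi=0$. Both inequalities hold in these two cases. In the other cases it suffices to show that $\Psi\geq m/2$, and this is clear when $b\geq2$.

Let $b=1$ and $a\geq1$. Then $m=1$ would give $a=g$ and $\sigma_g+\sigma_{g+1}=-1$. So $m\geq3$ and $\Psi\geq2(m-1)\geq m/2$. Finally, let $b=0$ and $a\geq1$, so that $m\geq2$. If $a\geq2$, then $\Psi\geq3m-4\geq m/2$. If $a=1$, then $m=n-2\geq4$ and $\Psi=m-2\geq m/2$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{The main term}

\begin{lemma}\label{small}
Let $Z\to\infty$ with $X$, and suppose that $Z=O(X)$. Then the number of curves $C_f$ with $H(f)\leq X$ that have a rational point of height at most $Z$ is $(\gamma_g+o(1))X^{n+1/2}$.
\end{lemma}

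\begin{proof}
Let $(a:b)$ have height $h=O(X)$, with $|a|=h$, say. The value $f(a,b)$ determines $f_n$ modulo $a$. Once $f_n$ is chosen, it determines $f_{n-1}$ modulo $a$, and so on; at the end it determines $f_0$. So each value is taken by $O((X/h)^n)$ forms. There are $O(X^{1/2}h^{n/2})$ squares among the possible values. Thus $f(a,b)$ is a square for $O(X^{n+1/2}h^{-n/2})$ forms. Since $n\geq6$, the points with $h_0<h\leq Z$ account for $O(X^{n+1/2}/h_0)$ forms.

Now fix $(a:b)$. The map $f\mapsto f(a,b)$ sends $\Z^{n+1}$ onto $\Z$. Let $\varphi$ be the density of the image of Lebesgue measure on $[-1,1]^{n+1}$; it is even, piecewise continuous, and compactly supported. Each integer $j$ is taken by $X^n\varphi(j/X)+O_{a,b}(X^{n-1})$ forms. Summing over squares $j$ gives $X^{n+1/2}$ times
$$\int_0^\infty\varphi(\tau^2)\,d\tau+o(1)=\frac14\int_{[-1,1]^{n+1}}\frac{df_0\cdots df_n}{|f(a,b)|^{1/2}}+o(1).$$
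Only $O(X^n)$ forms take square values at two fixed distinct points, or have discriminant zero. We conclude by letting first $X$ and then $h_0$ tend to infinity. The first paragraph also shows that the series for $\gamma_g$ converges.
\end{proof}

It remains to bound the number of curves that have a point of height at most $X^\kappa$, but none of height at most $C_2X$. In each of the next two subsections we choose $q,q',w_0,\varepsilon$, and take $M$ from Theorem~\ref{box} with $K=4n+1$. By Proposition~\ref{exc}, we may assume that $f$ is not exceptional. Proposition~\ref{lift} then gives a point $(v,P,u)\in\DD_M(\Q)$ with $v$ integral, $f_v=f$, and $H(P)\leq X^\kappa$. Every pencil in $\GL_n(\Z)\cdot v$ carries such a point.

Let $N(s)$ be the number of these forms for which the chosen $v$ has shape $s$. By Lemma~\ref{deep} we have $s_gs_{g+1}\geq1$, so Lemma~\ref{cusp} applies. By (\ref{mult}) and (\ref{triv}),
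\begin{equation}\label{first}
N(s)\ll X^{n+1/2}\exp(-\Psi).
\end{equation}
Suppose further that $T\geq X^{1/(4n)}$, that $T^\beta\geq X^\kappa$, and that $\BB\supset\BB(s)$ is a box whose sides are at least $T$ and are $O(X)$. Then, for large $X$, Theorem~\ref{box} and the first inequality of Lemma~\ref{cusp} improve this to
\begin{equation}\label{second}
N(s)\ll X^{n+1/2}\,\max\{1,s_1\}^n\;T^{-S}\;\frac{\#\BB}{\#\BB(s)}.
\end{equation}

\subsection{Proof of Theorem~\ref{zero}}

Take $q=0$, $q'=1$, $w_0=\frac15$, and $\varepsilon=\frac25$. Then $d=4^g$, and (\ref{params}) gives
$$S=1-\frac75\cdot\frac7{10}=\frac1{50},\qquad\beta=\frac{2\cdot4^g}{75}=\frac{4n\kappa}3.$$
Put $T=s_1^2$, so that $T\ll X^{1/n}$. If $T<X^{3/(4n)}$, then (\ref{first}) and the first inequality of Lemma~\ref{cusp} give $N(s)\ll X^{n+7/8}$. Otherwise $T^\beta\geq X^\kappa$, and (\ref{second}) with $\BB=\BB(s)$ gives
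$$N(s)\ll X^{n+1/2}\,T^{n/2-1/50}\ll X^{n+1-1/(50n)}.$$
Summing over the $O((\log X)^n)$ shapes, and adding the forms counted in Lemma~\ref{small} and Proposition~\ref{exc}, we obtain Theorem~\ref{zero}. $\Box$

\subsection{Proof of Theorem~\ref{main}}

Take $q=\lceil(6n+36)/19\rceil$, $q'=0$, $w_0=1$, and $\varepsilon=1/n$. Then $\nu>n/19-9$ and $W\leq n$, so
$$S\geq\frac{19}{12}\,q-2\geq\frac n2+1,\qquad\beta\geq\frac{2^{n/19-10}}{3n}\geq4n\cdot2^{n/20}\geq4n\kappa.$$
Here we have used that $2^{n/380}\geq12288\,n^2$ for $n\geq2\cdot10^4$.

Put $T=s_1s_2$. If $T<X^{1/(4n)}$, then the second inequality of Lemma~\ref{cusp} gives $\Psi\geq\frac1{16}\log X-O(1)$. Hence $N(s)\ll X^{n+1/2-1/16}$ by (\ref{first}).

Otherwise $T^\beta\geq X^\kappa$. All sides of $\BB(s)$ are at least $T$, except possibly those for $a_{11}$ and $b_{11}$. Enlarge these two to $n^2T$. The resulting box satisfies $\#\BB/\#\BB(s)\ll T^2\max\{1,s_1\}^{-4}$. Since $\max\{1,s_1\}^2\leq T$, the estimate (\ref{second}) gives
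$$N(s)\ll X^{n+1/2}\,T^{n/2-S}\leq X^{n+1/2-1/(4n)}.$$
The sum over all shapes is therefore $o(X^{n+1/2})$. Lemma~\ref{small} with $Z=C_2X$ now gives $N_\kappa(X)\leq(\gamma_g+o(1))X^{n+1/2}$. With $Z=X^{\min\{\kappa,1\}}$, it gives the matching lower bound. $\Box$

\subsection{Proof of Theorem~\ref{all}}

Apply (EM) to $z^2-f(x,1)$, with $D=n$ and $\eta=\log X$; the points above $(1:0)$ have height $1$. For $X$ large in terms of $g$, every rational point on a curve of height at most $X$ then has height at most $X^\kappa$, where
$$\kappa=(15n)^{2\cdot10^9}+1.$$
So $N_\kappa(X)$ counts all the curves with a rational point.

The function $\log_2(15n)/g$ is decreasing in $g$. At $g=5\cdot10^{10}$ we have $15n<2^{41}$. From there on $\kappa\leq2^{1.64g}+1\leq4^g/(100(g+1))$, and Theorem~\ref{zero} gives $\rho_g=1$. At $g=10^{12}$ we have $15n<2^{45}$. From there on $\kappa\leq2^{0.09g}+1\leq2^{g/10}$, and Theorem~\ref{main} gives the asymptotic formula. $\Box$

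\end{document}
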